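\documentclass[reqno]{amsart}
\usepackage{enumerate,amsmath,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\mH}{\mathbb H}
\newcommand{\mR}{\mathbb R}
\newcommand{\mS}{\mathbb S}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mM}{\mathbb M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\La}{\Lambda}
\newcommand{\Ls}{\Lambda^{\sharp}}
\newcommand{\si}{\sigma}

\begin{document}

\title{Hyperbolic handles and the Yamabe invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ arise from a closed $n$-manifold $M$ by a surgery of dimension $k\le n-3$. Ammann, Dahl and Humbert proved that $\si(N)\ge\min(\si(M),\La_{n,k})$ and estimated their constant $\La_{n,k}$ from below. We prove a surgery formula with a new constant. For $2\le k\le n/2-1$ it equals $\min(\La_{n,1},\La_{n,2})$, so it does not depend on $k$. For all $k\le n/2$ it is $\si(S^n)-O(1/n)$, whereas $\La_{n,\lfloor n/2\rfloor}<\si(S^n)-\frac12$ for large $n$. In particular $\si(S^n)-\si(S^m\times S^{n-m})$ tends to $0$ as $n\to\infty$, uniformly in $m$. The proof replaces the core disk of a handle by a large arithmetic hyperbolic manifold and removes the extra topology by surgeries of lower dimension.
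\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Results}

On a Riemannian manifold $(M,g)$ of dimension $n\ge3$ with scalar curvature $s^g$ we consider
\[
Q^g(u):=\int_M\bigl(a_n|du|^2+s^gu^2\bigr)\,dv^g,\qquad
\mu(M,g):=\inf_{0\ne u\in C_c^\infty(M)}\frac{Q^g(u)}{\|u\|_{p_n}^2},
\]
with $a_n:=\frac{4(n-1)}{n-2}$ and $p_n:=\frac{2n}{n-2}$. The number $\mu(M,g)$ is the \emph{conformal Yamabe constant}. If $M$ is closed, its \emph{smooth Yamabe invariant} is $\si(M):=\sup_g\mu(M,g)$. Aubin showed that both are at most
\[
\si_n:=\si(S^n)=n(n-1)\omega_n^{2/n},
\]
where $\omega_n$ is the volume of the unit sphere $\mS^n$. Note that $\si_n/n\to2\pi e$.

Suppose that $N$ arises from a closed manifold $M$ by a surgery of dimension $k\le n-3$. The following is known.
\begin{itemize}
\item If $\si(M)>0$ then $\si(N)>0$, by Gromov--Lawson and Schoen--Yau.
\item If $k=0$ then $\si(N)\ge\si(M)$, by Kobayashi \cite{Ko}.
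\item One always has $\si(N)\ge\min(\si(M),0)$, by Petean and Yun \cite{PY}.
\end{itemize}
Ammann, Dahl and Humbert \cite{ADH1} combined these statements into the formula
\begin{equation}\label{old}
\si(N)\ge\min(\si(M),\La_{n,k}),\qquad \La_{n,k}>0 .
\end{equation}
Their constant is defined through solutions of the Yamabe equation on the model spaces
\[
\mM_c:=\mH^v_c\times\mS^w,\qquad v:=k+1,\quad w:=n-k-1,\quad 0\le c\le1,
\]
where $\mH_c^v$ is the simply connected space form of curvature $-c^2$. They found explicit lower bounds for $2\le k\le n-4$ in \cite{ADH2,ADH3}, and for six further pairs $(n,k)$ in \cite{ADH4}. Ammann and Gro\ss e \cite[Theorem~3.1]{AG} proved that
\begin{equation}\label{AG}
\La_{n,k}=\inf_{0\le c\le1}\mu(\mM_c)\qquad\text{if $k\le n-4$ or $n\le 6$}.
\end{equation}

No estimate for $\La_{n,k}$, however good, can get past the flat model $\mM_0=\mR^v\times\mS^w$. The same model appears when the first factor of $\mS^v\times\mS^w$ is expanded, see \cite{AFP}. We show that it can be avoided for every $k\ge3$. Set
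\[
c_{n,k}:=\begin{cases}0&\text{if }k\le2,\\[1mm]
\min\Bigl(1,\sqrt{\tfrac{w(w-1)}{v(v-1)}}\,\Bigr)&\text{if }k\ge3,\end{cases}
\]
and
\[
\lambda_{n,k}:=\inf_{c_{n,k}\le c\le1}\mu(\mM_c),\qquad
\Ls_{n,k}:=\min_{0\le i\le k}\lambda_{n,i}.
\]

\begin{theorem}\label{main}
Let $N$ arise from a closed $n$-manifold $M$ by a surgery of dimension $k\le n-3$. Then
\[
\si(N)\ge\min(\si(M),\Ls_{n,k}).
\]
In particular, for all $k$ with $2\le k\le\frac n2-1$,
\[
\si(N)\ge\min(\si(M),\La_{n,1},\La_{n,2}).
\]
\end{theorem}

The second statement follows from the first and \eqref{AG}. Indeed, $\lambda_{n,0}=\si_n$, and for $3\le i\le\frac n2-1$ we have $c_{n,i}=1$, so that $\lambda_{n,i}=\mu(\mM_1)=\si_n$. The next theorem makes the constant explicit and compares it with $\La_{n,k}$.

\begin{theorem}\label{explicit}
Let $n\ge4$ and $1\le k\le n-3$.
\begin{enumerate}[\rm(i)]
\item We have
\[
\frac{\Ls_{n,k}}{\si_n}\ge
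\begin{cases}
1-\frac{k}{(n-2)(n-k-1)}&\text{for all }k,\\[1mm]
1-\frac{2}{(n-2)(n-3)}&\text{for }k\le\frac n2-1,\\[1mm]
1-\frac{48}{n^2-4}&\text{for }k\le\frac n2 .
\end{cases}
\]
\item There is an absolute constant $C$ such that for $k\le\frac{2n}3$ both $\La_{n,k}$ and $\mu(\mR^{k+1}\times\mS^{n-k-1})$ are at most
\[
\Bigl(1-\frac{k^2}{8n^3}+\frac C{n^2}\Bigr)\si_n .
\]
\item There are absolute constants $C',\varepsilon>0$ such that $\Ls_{n,k}$ is strictly larger than both $\La_{n,k}$ and $\mu(\mR^{k+1}\times\mS^{n-k-1})$ whenever $C'\sqrt n\le k\le(\frac12+\varepsilon)n$.
\end{enumerate}
\end{theorem}

Thus any sequence of surgeries of dimensions at most $n/2$ satisfies
\[
\si(N)\ge\min\bigl(\si(M),\,\si_n-O(1/n)\bigr).
\]
By Aubin's bound this is optimal up to the term $O(1/n)$. It cannot be derived from \eqref{old}, because (ii) gives $\liminf_n(\si_n-\La_{n,\lfloor n/2\rfloor})\ge\pi e/16>\frac12$. In Section~\ref{sec.top} we apply it to products of spheres, sphere bundles and exotic spheres.

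For the pairs $(4,1)$, $(5,1)$, $(5,2)$, $(6,3)$, $(9,1)$, $(10,1)$ treated in \cite{ADH4}, the elementary first bound in (i) gives $46.1$, $70.2$, $52.6$, $60.1$, $144.8$, $162.4$ in place of $38.9$, $56.6$, $45.1$, $49.9$, $109.2$, $102.6$.

Some questions remain open. For $k\le2$ our construction uses the same model spaces as \cite{ADH1}. For $k\ge3$ we prove the strict inequality $\Ls_{n,k}>\La_{n,k}$ only in the range given in (iii). We do not determine the best constant for fixed $n$, and we do not know whether a constant $\si_n-o(1)$ is possible for all $k\le n-3$.

\section{Preliminaries}

\subsection{Notation and model spaces}

We keep the notation $v=k+1$ and $w=n-k-1\ge2$. We write $\xi^m$ for the Euclidean metric, $\rho^m$ for the metric of $\mS^m$, and $D^m$ for the closed unit disk. For a closed connected manifold $X$, removing an open ball gives $X^\circ$. In horospherical coordinates the metric and the scalar curvature of $\mM_c$ are
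\[
G_c=dt^2+e^{2ct}\xi^k+\rho^w,\qquad s_c=w(w-1)-c^2v(v-1).
\]
We put $\mu_c:=\mu(\mM_c)$. A manifold conformal to a non-empty open subset of $\mS^n$ has Yamabe constant $\si_n$. This applies to $\mM_1$ and to $\mR\times\mS^{n-1}$.

\subsection{Strategy of proof}

A surgery replaces $S^k\times D^{w+1}$ by $D^v\times S^w$. Near the surgery sphere, $M$ is conformally close to $\mM_1$. To close up the first factor by a disk, the construction in \cite{ADH1} passes through all the spaces $\mM_c$, down to $c=0$. We close it up by $X^\circ$ instead, where $X$ is a closed hyperbolic manifold of large injectivity radius. Then $c$ only has to decrease until $s_c$ becomes positive.

This produces the wrong manifold. If $H_1(X;\mZ)$ were zero, and $X$ bounded a parallelizable manifold, the error could be corrected by surgeries of dimension less than $k$, and we could argue by induction. We therefore construct $X$ so that its first homology is generated by closed geodesics with wide disjoint tubes. Each tube, multiplied by $S^w$, is replaced by $D^2\times S^{k-1}\times S^w$. The metric on this piece is also supplied by the induction hypothesis. The geodesics may be very long compared with the width of their tubes, so the induction has to be carried out for families of manifolds.

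\subsection{Uniform families}

Let $\cM$ be a family of closed, possibly disconnected, Riemannian $n$-manifolds. It has \emph{bounded geometry} if the injectivity radii have a common positive lower bound, and the curvature tensor and each of its covariant derivatives have common bounds. We call $\cM$ \emph{uniform} if in addition there is a $\kappa>0$ such that
\[
Q^g(u)\ge\kappa\|u\|_2^2
\]
on every member. As the scalar curvature is bounded, $Q^g(u)$ then also controls $\|u\|_{H^1}^2$ uniformly. We write $\mu(\cM)$ for the infimum of the Yamabe constants of the members, or equivalently of their components.

The following lemma is a standard concentration argument. Related arguments appear in \cite{ADH1,AFP} and, for towers of coverings, in \cite{Ak}.

\begin{lemma}\label{limit}
Let $(N_j,g_j)$ be a uniform sequence of closed connected manifolds and let $\lambda\le\si_n$. If every pointed smooth limit of a subsequence has Yamabe constant at least $\lambda$, then $\liminf\mu(N_j,g_j)\ge\lambda$.
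\end{lemma}

\begin{proof}
Pass to a subsequence with $\mu(N_j,g_j)\to m\ge0$. Let $u_j>0$ be Yamabe minimizers with $\|u_j\|_{p_n}=1$, and let $x_j$ be a maximum point of $u_j$. The $u_j$ are bounded in $H^1$, and $1\le u_j(x_j)^{p_n-2}\|u_j\|_2^2$. Hence $u_j(x_j)$ is bounded away from zero.

If $u_j(x_j)$ is bounded along a subsequence, let $Z$ be a pointed limit of $(N_j,g_j,x_j)$. Otherwise rescale metric and function so that the maximum is $1$, and let $Z=\mR^n$ be the limit. In both cases $\mu(Z)\ge\lambda$. Elliptic estimates give a solution $u$ of $a_n\Delta u+su=mu^{p_n-1}$ on $Z$ with $0<\|u\|_{p_n}\le1$. In the first case $u\in H^1(Z)$, and in the second $du\in L^2(\mR^n)$. Thus $u$ can be approximated by compactly supported functions, and
\[
\lambda\|u\|_{p_n}^2\le Q(u)=m\|u\|_{p_n}^{p_n}\le m\|u\|_{p_n}^2.\qedhere
\]
\end{proof}

\begin{definition}\label{adm}
Let $A$ and $A'$ be compact $n$-manifolds whose boundary collars are identified. The pair $(A,A')$ is \emph{$\La$-admissible} if the following holds. Suppose we are given a uniform family $\cM$, a collection of pairwise disjoint embeddings of $A$ into its members which all induce the same metric $g_A$, and a number $\lambda<\min(\La,\mu(\cM))$. Then there is a metric on $A'$, equal to $g_A$ near the boundary, such that replacing every copy of $A$ by this Riemannian manifold gives a uniform family $\cM'$ with $\mu(\cM')>\lambda$.
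\end{definition}

Two properties follow directly from the definition. If $(A,A')$ and $(A',A'')$ are $\La$-admissible, so is $(A,A'')$. If $B'$ arises from $B$ by a $\La$-admissible replacement in the interior, then $(B,B')$ is $\La$-admissible.

\section{Gluing along a submanifold}\label{sec.glue}

The neck used here is a variant of the one in \cite{ADH1}. We need it for more general caps, and with a uniform lower bound for $Q$.

Fix $c\in[0,1]$ with $s_c>0$ and set $R_j:=e^{(7+c)j/2}$. For each large integer $j$ let $\cM_j$ be a family of closed Riemannian $n$-manifolds. Assume that each member $(M,g)$ comes with a closed Riemannian $k$-manifold $(P,h)$, an embedding $P\times D^{w+1}\subset M$, and a compact Riemannian $v$-manifold $Y$ with $\partial Y=P$. We make the following assumptions, with all bounds independent of $j$ and of the member.
\begin{enumerate}[(G1)]
\item The union of the $\cM_j$ is uniform.
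\item The manifolds $(P,h)$ have bounded geometry. On $P\times D^{w+1}$ the metric $g$ is uniformly equivalent to $h+\xi^{w+1}$, and its covariant derivatives of each order with respect to $h+\xi^{w+1}$ are bounded.
\item The manifold $Y$ has a collar $[0,j]\times P$ with metric $dr^2+R_j^2e^{2cr}h$, where $r=0$ on $\partial Y$. Away from the boundary the manifolds $Y$ have bounded geometry. As $j\to\infty$ they converge smoothly to $\mH^v_c$, for any choice of base points whose distance from $\partial Y$ tends to infinity.
\end{enumerate}
Let $\cN_j$ be the family obtained by replacing each $P\times D^{w+1}$ by $Y\times S^w$.

\begin{proposition}\label{glue}
The members of $\cN_j$ carry metrics for which $\cN_j$ is uniform when $j$ is large, and
\[
\liminf_{j\to\infty}\mu(\cN_j)\ge\min\Bigl(\inf_j\mu(\cM_j),\ \inf_{c\le c'\le1}\mu_{c'}\Bigr).
\]
These metrics equal $g$ outside $Y\times S^w$ and near its boundary. On each component of $Y\times S^w$ they depend only on $j$, $c$, and the metrics of the corresponding parts of $Y$, $P$ and $P\times D^{w+1}$.
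\end{proposition}

\begin{proof}
\emph{Step 1. The metric.}
Let $y$ be the coordinate on $D^{w+1}$. Put $t:=-\ln|y|$ in the tube and $t:=0$ outside it. Let $\varrho$ be a fixed smooth positive function of $|y|\in(0,1]$, equal to $|y|$ for $|y|\le\frac12$ and to $1$ near $|y|=1$, and extend it by $1$. Choose a smooth function $\chi:\mR\to[0,1]$ which vanishes on $(-\infty,0]$ and satisfies $\chi(1-x)=1-\chi(x)$. On $\{t\le3j\}$ set
\[
\tilde g:=\varrho^{-2}\hat g,\qquad \hat g:=g+\chi(t/j-1)\,(h+\xi^{w+1}-g).
\]
For $2j\le t\le3j$ this is $dt^2+e^{2t}h+\rho^w$. We continue it to $2j\le t\le5j$ as
\[
\tilde g:=dt^2+e^{2f(t)}h+\rho^w,\qquad f(2j)=2j,\quad f'(t)=1-(1-c)\chi(t/j-3).
\]
Then $c\le f'\le1$, and all higher derivatives of $f$ are $O(1/j)$. For $t\ge4j$ we have $e^{f}=R_je^{c(t-4j)}$. So we can attach $Y\times\mS^w$ by setting $r=t-4j$. Put $t:=5j$ on the rest of $Y\times S^w$.

\emph{Step 2. The limit spaces.}
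The metrics $\tilde g$ have bounded geometry by (G1)--(G3). On $\{t\le3j\}$ this is seen by dilating the coordinates of $P\times D^{w+1}$ near a given point by the value of $\varrho^{-1}$ there. Now let $j\to\infty$ and choose base points $x_j$. After passing to a subsequence we are in one of four cases.
\begin{itemize}
\item $t(x_j)$ is bounded. Balls of fixed radius about $x_j$ are eventually conformal to subsets of members of $\cM_j$. The limit has Yamabe constant at least $\inf_j\mu(\cM_j)$.
\item $t(x_j)\to\infty$ and $t(x_j)\le5j/2$. After dilation, $\hat g$ converges to a metric with constant coefficients on $\mR^k\times(\mR^{w+1}\setminus\{0\})$. The limit of $\tilde g$ is conformal to it, so its Yamabe constant is $\si_n$.
\item $5j/2\le t(x_j)\le9j/2$. The limit is $\mM_{c'}$ with $c'=\lim f'(t(x_j))\in[c,1]$.
\item $t(x_j)\ge9j/2$. The limit is $\mM_c$ by (G3).
\end{itemize}
By Lemma~\ref{limit} it remains to prove that
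\begin{equation}\label{coercive}
Q^{\tilde g}(u)\ge\kappa\|u\|_2^2
\end{equation}
for large $j$, with $\kappa>0$ independent of $j$ and of the member.

\emph{Step 3. Proof of \eqref{coercive}.}
We first consider functions supported in one of the sets
\[
U_1=\{t<j\},\quad U_2=\{\tfrac j2<t<3j\},\quad U_3=\{2j<t<5j\},\quad U_4=\{t>4j\}.
\]
On $U_1$ and $U_2$ put $\hat u:=\varrho^{-(n-2)/2}u$. Then
\[
Q^{\tilde g}(u)=Q^{\hat g}(\hat u),\qquad \int u^2\,dv^{\tilde g}=\int\varrho^{-2}\hat u^2\,dv^{\hat g}.
\]
Since $w+1\ge3$, Hardy's inequality holds in the variable $y$. On $U_1$ we have $\hat g=g$, and (G1) and (G2) give
\[
\int\varrho^{-2}\hat u^2\,dv^g\le C\|\hat u\|_{H^1}^2\le C'Q^g(\hat u).
\]
On $U_2$ the metric $\hat g$ is uniformly equivalent to $h+\xi^{w+1}$, and
\[
|s^{\hat g}|\le C(1+j^{-1}|y|^{-2})\le C(e^{-j}+j^{-1})|y|^{-2}.
\]
Together with $\int|y|^{-2}\hat u^2\le C\int|d\hat u|^2$ this gives \eqref{coercive} on $U_2$ for large $j$.

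On $U_3$ we have $s^{\tilde g}=w(w-1)-k(k+1)f'^2+o(1)$. Expanding $\int(\partial_tu+\frac k2f'u)^2e^{kf}dt\ge0$ yields
\[
\int(\partial_tu)^2e^{kf}\,dt\ge\int\Bigl(\frac{k^2}4f'^2+\frac k2f''\Bigr)u^2e^{kf}\,dt .
\]
This proves \eqref{coercive} on $U_3$, because
\[
w(w-1)-k(k+1)f'^2+\frac{a_nk^2}4f'^2=(w-1)\Bigl(w-\frac{kf'^2}{n-2}\Bigr)\ge1 .
\]
On $U_4$ the scalar curvature converges uniformly to $s_c>0$, so \eqref{coercive} holds there too.

Finally choose functions $\zeta_i$ of $t/j$, supported in $U_i$, with $\sum\zeta_i^2=1$. Then $|d\zeta_i|_{\tilde g}\le C/j$, and
\[
Q^{\tilde g}(u)=\sum_iQ^{\tilde g}(\zeta_iu)-a_n\int\sum_i|d\zeta_i|^2u^2\,dv^{\tilde g}.
\]
This gives \eqref{coercive} for arbitrary $u$ when $j$ is large.
\end{proof}

\section{Hyperbolic handles}

Throughout this section $v\ge4$, and homology has integer coefficients.

\subsection{Generating homology by geodesics with wide tubes}

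\begin{proposition}\label{hyp}
For every $R\ge1$ there are a closed connected $v$-manifold $X$ of curvature $-1$, a point $x\in X$, and simple closed geodesics $\gamma_0,\dots,\gamma_b$ with the following properties.
\begin{enumerate}[\rm(i)]
\item The injectivity radius of $X$ is at least $R$. The ball of radius $R$ about $x$ and the tubes of radius $R$ about the $\gamma_i$ are embedded and pairwise disjoint.
\item The $\gamma_i$ generate $H_1(X)$.
\item $X$ bounds a compact stably parallelizable manifold.
\end{enumerate}
\end{proposition}

We spread the geodesics along a long cyclic covering. A similar idea was used in dimension three by Brock and Dunfield \cite{BD}.

\begin{proof}
We use the following known results.
\begin{itemize}
\item Cocompact arithmetic lattices of simplest type, which exist in $\mathrm{Isom}(\mH^v)$ for every $v$, virtually embed in right-angled Coxeter groups \cite{BHW}. Hence they are virtually residually finite rationally solvable (RFRS) \cite{Agol}.
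\item Their first $L^2$-Betti number vanishes for $v\ge3$ \cite{Do}.
\item An infinite finitely generated virtually RFRS group with vanishing first $L^2$-Betti number has a finite index subgroup which maps onto $\mZ$ with finitely generated kernel \cite{Ki}.
\item Every closed hyperbolic manifold has a stably parallelizable finite covering (Deligne and Sullivan, see \cite{Su}).
\end{itemize}
The existence of a surjection to $\mZ$ with finitely generated kernel passes to subgroups of finite index. So there are a closed stably parallelizable manifold $\Gamma_0\backslash\mH^v$ and a surjection $\varphi:\Gamma_0\to\mZ$ with finitely generated kernel. Choose a smooth function $\tau:\mH^v\to\mR$ with $\tau(gp)=\tau(p)+\varphi(g)$ for $g\in\Gamma_0$. It is Lipschitz, say with constant $L$.

\emph{Step 1. Ascending paths.}
Fix $o\in\mH^v$. Choose $\alpha\in\Gamma_0$ with $\varphi(\alpha)\ge1$, and a conjugate $\beta$ of $\alpha$ with a different attracting fixed point. After replacing both by high powers, there is a $D_0$ such that every geodesic line $l$ satisfies
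\begin{equation}\label{avoid}
d(o,l)\ge D_0\quad\Longrightarrow\quad\max\bigl(d(\alpha o,l),d(\beta o,l)\bigr)\ge d(o,l).
\end{equation}
To see this, let $y\in l$ be closest to $o$. The Gromov products $(\alpha^mo\,|\,\beta^mo)_o$ are bounded in $m$. By hyperbolicity, one of the points $p\in\{\alpha^mo,\beta^mo\}$ satisfies $d(p,y)\ge d(o,y)+d(o,p)-C$, with $C$ independent of $m$ and $l$. Fix $m$ so that both points have $d(o,p)\ge C+1$. If $d(o,l)$ is large, the projection of $p$ to $l$ is within distance $1$ of $y$, and \eqref{avoid} follows.

An \emph{ascending path} is a sequence $x_i=g_io$, $i\in\mZ$, with $g_i\in\Gamma_0$ and $g_{i+1}\in\{g_i\alpha,g_i\beta\}$. Its steps have length at most $S:=\max(d(o,\alpha o),d(o,\beta o))$, and each step increases $\tau$ by at least $1$. So it is a quasi-geodesic. By the Morse lemma it lies within Hausdorff distance $C_0$ of a geodesic line, and points $p,p'$ of that line satisfy
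\begin{equation}\label{height}
d(p,p')\le C_1\bigl(|\tau(p)-\tau(p')|+1\bigr).
\end{equation}
Here $C_0$ and $C_1$ do not depend on the path. Put $D:=\max(D_0,10R+C_0)$ and choose
\[
R'>\max\bigl(2(D+S),\ 10R+C_1(10RL+1)\bigr).
\]

\emph{Step 2. Geodesics in the infinite cyclic covering.}
By residual finiteness there is a normal subgroup $\Gamma_1\subset\Gamma_0$ of finite index whose non-trivial elements move every point by more than $2R'$. The group $K:=\Gamma_1\cap\ker\varphi$ is finitely generated and normal in $\Gamma_0$. Thus $\Gamma_0$ acts isometrically on $X_\infty:=K\backslash\mH^v$, the function $\tau$ descends to $X_\infty$, and $H:=H_1(X_\infty)$ is finitely generated.

Call a closed geodesic in $X_\infty$ \emph{tight} if it is a distance preserving embedding of a circle. If a closed geodesic is not tight, a shortcut between two of its points shows that it is homologous to the sum of two shorter loops. Since $X_\infty$ covers a closed hyperbolic manifold, every essential loop can be shortened to a closed geodesic, and only finitely many lengths occur below any bound. By induction on the length, tight geodesics generate $H$. Distinct lifts to $\mH^v$ of a tight geodesic are at least $R'$ apart. Otherwise a connecting segment and an arc of the geodesic would form an essential loop of length less than $2R'$.

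Fix finitely many tight geodesics which generate $H$. For each integer $q\ge1$, the element $\alpha$ acts with finite order on $H/qH$. Suitable powers of $\alpha$ therefore move each of these geodesics to arbitrarily large values of $\tau$ without changing its class modulo $q$. Taking $q=2$, we find tight geodesics at mutual distances at least $R'$ which generate $H/2H$. They generate a subgroup of $H$ of some finite index $q'$, and this subgroup contains $q'H$. Repeating the argument with $q=q'$, further out, gives a second collection which generates $H/q'H$. Together we obtain tight geodesics $\gamma_1,\dots,\gamma_b$ at mutual distances at least $R'$ which generate $H$.

Let $\cL\subset\mH^v$ be the union of their lifts. It consists of lines at mutual distances at least $R'$, and it lies in a slab $\{|\tau|\le T\}$.

\emph{Step 3. Closing up.}
Start at a point $x_0=g_0o$ with $\tau(x_0)<-T-LR'$. We choose ascending steps so that $d(x_i,\cL)\ge D$ for all $i$. If $d(x_i,\cL)\ge D+S$, either step will do. Otherwise exactly one line of $\cL$ is closer to $x_i$ than $D+S$, and we choose the step by \eqref{avoid}. We stop at a point $x_m=g_mo$ with $\tau(x_m)>T+LR'$. Put $z:=g_mg_0^{-1}$, so that $\varphi(z)>2T+2LR'$.

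The rule $g_{i+m}=zg_i$ extends our points to a $z$-invariant ascending path. The new points satisfy $|\tau|>T+LR'$. Hence the whole path has distance at least $D$ from $\cL$, and thus from every $z^i\cL$. The axis $l_0$ of $z$ is $C_0$-close to the path. Since $z^i\cL$ is $K$-invariant, all lines $\kappa l_0$ with $\kappa\in K$ are at least $10R$ away from all $z^i\cL$. Different sets $z^i\cL$ are at least $R'$ apart, as one sees from the values of $\tau$.

Next suppose that $d(\kappa p,p')\le10R$ for some $p,p'\in l_0$ and $\kappa\in K$. Then $|\tau(p)-\tau(p')|\le10RL$. By \eqref{height} we get $d(\kappa p,p)<R'$, and so $\kappa=1$.

For an integer $e\ge1$ let
\[
X_e:=\bigl(K\rtimes\langle z^e\rangle\bigr)\backslash\mH^v .
\]
This is a finite covering of $\Gamma_0\backslash\mH^v$. Its injectivity radius is at least $R'$, because group elements outside $K$ change $\tau$ by at least $\varphi(z)$. Let $\gamma_0$ be the image of $l_0$. Then $\gamma_0,\dots,\gamma_b$ generate $H_1(X_e)$, and their tubes of radius $4R$ are embedded and disjoint. Take $x$ at distance $5R/2$ from $\gamma_0$. This gives (i) and (ii) for every $e$.

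\emph{Step 4. The choice of $e$.}
The manifold $X_1$ is stably framed, and $X_e$ is the pull-back of the $e$-fold covering of $S^1$ by a map $X_1\to S^1$. Since $\Omega_v^{\rm fr}(S^1)=\Omega_v^{\rm fr}\oplus\Omega_{v-1}^{\rm fr}$, this map is framed bordant to the union of a constant map $E\to S^1$ and a projection $F\times S^1\to S^1$, where $F\times S^1$ has a product framing. Pulling back the bordism shows that $X_e$ is framed bordant over $S^1$ to the union of $e$ copies of $E$ and of $F\times S^1$, again with a product framing. If necessary we twist the framing of the whole bordism, using its map to $S^1$ and the generator of $\pi_1(\mathrm{SO})$, so that the factor $S^1$ gets the bounding framing. Taking for $e$ the order of the finite group $\Omega_v^{\rm fr}$ gives (iii).
\end{proof}

Attach $2$-handles along the $\gamma_i$ to the manifold in (iii). As $\pi_1(\mathrm{SO}(v-1))\to\pi_1(\mathrm{SO})$ is onto, the normal framings of the $\gamma_i$ can be chosen so that the result is stably parallelizable. We fix such framings. The new boundary $X'$ arises from $X$ by replacing the tubes by copies of $D^2\times S^{v-2}$. Since $v\ge4$, property (ii) gives $H_1(X')=0$.

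\subsection{Removing the extra topology}

We use the following theorem of Wall \cite{Wa1}. Let $W$ be a compact connected bordism from $\partial_0W$ to $\partial_1W$ which is a product over their boundaries. If $(W,\partial_0W)$ is $r$-connected and $r\le\dim W-4$, then $W$ is built from $\partial_0W$ by handles of index greater than $r$.

\begin{proposition}\label{remove}
Let $X'$ be a closed connected $v$-manifold with $H_1(X')=0$ which bounds a compact stably parallelizable manifold $V$. Let $w\ge2$. Then $D^v\times S^w$ arises from $X'^\circ\times S^w$, relative to the boundary, by surgeries of dimensions at most $v-2$.
\end{proposition}

\begin{proof}
Put $B:=D^v\times S^w$ and $B':=X'^\circ\times S^w$. It suffices to find a bordism $W$ between them, a product over the boundary, such that $(W,B)$ is $(w+1)$-connected. Indeed, $w+1\le\dim W-4$, so $W$ is then built from $B$ by handles of index at least $w+2$. Seen from $B'$ these have index at most $v-1$. Handles of index $0$ can be cancelled since $W$ is connected.

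\emph{The case $v\ge w+3$.}
Regard $V$ as a bordism between $D^v$ and $X'^\circ$. The manifold $V\times S^w$ is stably parallelizable and has dimension at least $2(w+2)$. Surgery in its interior below the middle dimension \cite[Theorem~1.2]{Wa2} turns the projection to $S^w$ into a $(w+2)$-connected map $W\to S^w$. Its restriction to $B$ is a homotopy equivalence, so $(W,B)$ is $(w+1)$-connected.

\emph{The case $v\le w+2$.}
By framed surgeries in the interior we make $V$ connected and simply connected. Wall's theorem with $r=1$, applied to $(V,\partial V)$, shows that $V$ is a handlebody with handles of index at most $v-1$. The parallelizable manifold $V\times D^w$ immerses in $\mR^{n+1}$ by Hirsch's theorem. Since $2(v-1)<n+1$, a generic immersion is injective on the spine, and hence on a neighborhood of it. Shrinking into this neighborhood gives an embedding of $V\times D^w$. In particular $X'$ embeds in $\mR^{n+1}$ with framed normal bundle.

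Place this embedding in a small ball in $D^v\times D^{w+1}$ and take the framed connected sum with $D^v\times\{0\}$. We obtain a framed embedding of $X'^\circ$ which is standard near the boundary. Let $W$ be the complement of a thin open tubular neighborhood. It is a bordism between $B$ and $B'$, and it is simply connected because the codimension is $w+1\ge3$. Duality and excision give
\[
H_i(W,B)\cong H^{n+1-i}(W,B')\cong H^{n+1-i}(D^v\times D^{w+1},X'^\circ)\cong\tilde H^{n-i}(X'^\circ).
\]
For $i\le w+1$ we have $n-i\ge v-1$, and the last group vanishes because $H^{v-1}(X'^\circ)\cong H_1(X')=0$. As $B$ is simply connected, the relative Hurewicz theorem completes the proof.
\end{proof}

\section{Conclusions}

\subsection{Estimates for the model spaces}

The next lemma adapts the H\"older argument of \cite{ADH2} to a one-dimensional factor.

\begin{lemma}\label{line}
If $Z$ has dimension $d\ge3$ and non-negative scalar curvature, then
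\[
\frac{\mu(\mR\times Z)}{\si_{d+1}}\ge\Bigl(\frac{a_{d+1}}{a_d}\,\frac{\mu(Z)}{\si_d}\Bigr)^{\frac d{d+1}}\ge\frac{a_{d+1}}{a_d}\,\frac{\mu(Z)}{\si_d}.
\]
\end{lemma}

\begin{proof}
Put $m:=d+1$. Apply $\mu(\mR\times\mS^d)=\si_m$ to the dilates of a function $\psi\in C_c^\infty(\mR)$ and optimize. This gives
\[
\si_m\|\psi\|_{p_m}^2\le m\Bigl(a_m\int\psi'^2\Bigr)^{1/m}\Bigl(\frac{\si_d}d\int\psi^2\Bigr)^{d/m}.
\]
For $u\in C_c^\infty(\mR\times Z)$ put $T:=a_m\int(\partial_tu)^2$, $U:=Q(u)-T$ and $F:=(\int u^2dt)^{1/2}$. We apply the last inequality on each line, raise it to the power $p_m/2$, integrate over $Z$, and use H\"older's inequality with exponents $d-1$ and $\frac{d-1}{d-2}$. The result is
\[
\si_m\|u\|_{p_m}^2\le m\,T^{1/m}\Bigl(\frac{\si_d}d\|F\|_{p_d}^2\Bigr)^{d/m}.
\]
Since $|dF|^2\le\int|d_Zu|^2dt$, $s^Z\ge0$ and $a_m\le a_d$, we have $U\ge\frac{a_m}{a_d}\mu(Z)\|F\|_{p_d}^2$. The first inequality now follows from $T+U\ge mT^{1/m}(U/d)^{d/m}$. The second holds because the base of the power is at most $1$.
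\end{proof}

\begin{proposition}\label{model}
Let $n\ge4$. The function $c\mapsto\mu_c$ is continuous on $(0,1]$, and for all $c\in[0,1]$
\begin{align}
\mu_c&\ge\Bigl(1-\frac k{w(n-2)}\Bigr)\si_n,\label{b1}\\
\mu_c&\ge\Bigl(1-\frac{3(1-c^2)}w\Bigr)\si_n.\label{b2}
\end{align}
\end{proposition}

\begin{proof}
The space $\mM_c$ is conformal to $\mR^k\times Z$, where $Z=(\mR\times S^w,e^{-2ct}(dt^2+\rho^w))$. We have $\mu(Z)=\si_{w+1}$ and $s^Z=e^{2ct}w(w-1)(1-c^2)\ge0$. Applying Lemma~\ref{line} $k$ times gives $\mu_c/\si_n\ge a_n/a_{w+1}$, which is \eqref{b1}.

For $c>0$ the metric $G_c$ is isometric to $c^{-2}dt^2+e^{2t}\xi^k+\rho^w$. Writing $d'$ for the differential along the level sets of $t$, we obtain
\[
c^{2/n}\mu_c=\inf_u\frac{\int_{\mM_1}\bigl(a_nc^2(\partial_tu)^2+a_n|d'u|^2+s_cu^2\bigr)\,dv}{\|u\|^2_{L^{p_n}(\mM_1)}}.
\]
This is an infimum of affine functions of $c^2$, so it is concave in $c^2$. In particular $\mu_c$ is continuous on $(0,1)$. The concave function equals $\si_n$ at $c^2=1$. At $c^2=\frac12$ it is, by \eqref{b1}, at least
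\[
\Bigl(1-\frac1n-\frac k{w(n-2)}\Bigr)\si_n\ge\Bigl(1-\frac{n-1}{w(n-2)}\Bigr)\si_n\ge\Bigl(1-\frac3{2w}\Bigr)\si_n .
\]
Concavity gives \eqref{b2} for $c^2\ge\frac12$, and for $c^2\le\frac12$ it follows from \eqref{b1}. Finally, \eqref{b2} and $\mu_c\le\si_n$ give continuity at $c=1$.
\end{proof}

\subsection{The surgery formula}

\begin{theorem}\label{local}
For $0\le k\le n-3$ the pair $(S^k\times D^{w+1},\,D^v\times S^w)$ is $\Ls_{n,k}$-admissible.
\end{theorem}

If $\si(M)>0$, Theorem~\ref{main} follows by applying this to the family with the single member $(M,g)$, for metrics with $\mu(M,g)>0$. If $\si(M)\le0$, it follows from \cite{PY}.

\begin{proof}
We fix $n$ and use induction on $k$. Let $A:=S^k\times D^{w+1}$. Let $\cM$, the copies of $A$, and $\lambda$ be as in Definition~\ref{adm}. We may assume $\lambda>0$.

For $k\le2$ we apply Proposition~\ref{glue} with $c=0$, $\cM_j=\cM$ and $h=\rho^k$. For each copy of $A$ the cap is $(D^v,R_j^2g_D)$, where $g_D$ is a fixed metric equal to $dr^2+\rho^k$ on a collar of width $1$. This proves the claim.

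Now let $k\ge3$. By induction, every sequence of surgeries of dimensions less than $k$ is $\Ls_{n,k}$-admissible. By Proposition~\ref{model} we can choose $c\in(0,c_{n,k})$ with $\inf_{c\le c'\le1}\mu_{c'}>\lambda$. Then $s_c>0$.

\emph{Step 1. The pieces which replace the tubes.}
The manifold
\[
E:=S^{k-1}\times\partial(D^2\times D^{w+1})\cong S^{k-1}\times S^{w+2}
\]
arises from $S^n$ by a surgery of dimension $k-2$. So it has a metric with Yamabe constant greater than $\lambda$, which we fix. For $m\ge2$ let $\Delta_m$ be the disk formed by $m$ copies of $D^2$ joined in a row by bands, attached along two fixed disjoint arcs $I_\pm\subset\partial D^2$. Put
\[
E_m:=S^{k-1}\times\partial(\Delta_m\times D^{w+1}).
\]
This manifold arises from $m$ copies of $E$ by $m-1$ disjoint replacements of
\[
S^{k-1}\times S^0\times D^{w+2}\quad\text{by}\quad S^{k-1}\times D^1\times S^{w+1},
\]
where the two disks $D^{w+2}$ are $I_\pm\times D^{w+1}$ in consecutive copies. Since $S^{k-1}$ has one cell of dimension $0$ and one of dimension $k-1$, this replacement consists of two surgeries, of dimensions $0$ and $k-1$. It is therefore $\Ls_{n,k}$-admissible. We perform it simultaneously at all places and for all $m$. The result is a uniform family $\{E_m\}$ with $\mu(\{E_m\})>\lambda$, in which all the inserted pieces carry the same metric.

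Consider the tube $\partial\Delta_m\times S^{k-1}\times\frac12D^{w+1}\subset E_m$. The circle $\partial\Delta_m$ consists of $4m-4$ arcs. Over these arcs, and near their end points, only finitely many different metrics occur, independently of $m$. Given $\ell\ge2$, take $m=\lceil\ell\rceil$ and parametrize $\partial\Delta_m$ by $\mR/\ell\mZ$, rescaling fixed parametrizations of the arcs by a common factor. We obtain embeddings
\begin{equation}\label{tubes}
(\mR/\ell\mZ\times S^{k-1})\times D^{w+1}\subset E_{\lceil\ell\rceil}
\end{equation}
which satisfy (G2) for $h=d\theta^2+\rho^{k-1}$, with bounds \emph{independent of $\ell$}. The complement of the open tube is $D^2\times S^{k-1}\times S^w$, with the standard identification of the boundary.

\emph{Step 2. The caps.}
For large $j$ define $r_j$ by $e^{cr_j}=2cR_j$. Take $X$ from Proposition~\ref{hyp} with $R=c(r_j+2j)$, and let $\ell_i\ge2R$ be the length of $\gamma_i$. The normal framing fixed after that proposition can be represented by a frame which rotates at a constant rate $\Omega_i\in\mathfrak{so}(k)$ relative to a parallel frame. We can take $|\Omega_i|\le C/\ell_i$ with $C=C(k)$, because the exponential map sends a bounded set onto $\mathrm{Spin}(k)$.

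Rescale $X$ to curvature $-c^2$. Around $x$ the metric is $dr^2+c^{-2}\sinh^2(cr)\rho^k$. Around $\gamma_i$ it is
\[
dr^2+c^{-2}\cosh^2(cr)\,d\theta^2+c^{-2}\sinh^2(cr)\,|d\nu+\Omega_i\nu\,d\theta|^2,
\]
where $(\theta,\nu)\in\mR/\ell_i\mZ\times S^{k-1}$. Let $Y_j$ be the complement of the sets $\{r<r_j\}$. On its boundary components put $h=\rho^k$ and $h=d\theta^2+\rho^{k-1}$, respectively. Both $r_j$ and $\min_i\ell_i$ tend to infinity with $j$. So for $r_j\le r\le r_j+2j$, the difference between the hyperbolic metric and
\[
dr^2+R_j^2e^{2c(r-r_j)}h
\]
tends to zero with all covariant derivatives. Using a cut-off function on $r_j+j\le r\le r_j+j+1$, we make the metric equal to the latter for $r\le r_j+j$. The injectivity radius of $X$ tends to infinity, so the $Y_j$ satisfy (G3).

\emph{Step 3. Gluing.}
We form $\cM_j$ from $\cM$ as follows. For each copy of $A$ in a member of $\cM$, add to this member the manifolds $E_{\lceil\ell_0\rceil},\dots,E_{\lceil\ell_b\rceil}$ as new components. The core of $A$ and the cores of the tubes \eqref{tubes} together form a copy of $\partial Y_j$. By Steps~1 and~2, the assumptions (G1)--(G3) hold and $\inf_j\mu(\cM_j)>\lambda$.

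Proposition~\ref{glue} gives a $j$ for which $\cN_j$ is uniform and $\mu(\cN_j)>\lambda$. The family $\cN_j$ arises from $\cM$ by replacing each copy of $A$ by one and the same Riemannian manifold, namely
\[
(Y_j\times S^w)\cup\bigsqcup_i\,(D^2\times S^{k-1}\times S^w)=X'^\circ\times S^w .
\]
By Proposition~\ref{remove} and the induction hypothesis, $(X'^\circ\times S^w,D^v\times S^w)$ is $\Ls_{n,k}$-admissible. Applying this to $\cN_j$ completes the induction.
\end{proof}

\subsection{Explicit constants}

\begin{proof}[Proof of Theorem~\ref{explicit}]
The first bound in (i) follows from \eqref{b1}, whose right-hand side decreases with $k$. The second follows from \eqref{b1} for $k\le2$, together with $\lambda_{n,i}=\si_n$ for $3\le i\le\frac n2-1$. If $3\le k\le\frac n2$, then $v\le w+2$ and $w\ge\frac n2-1$. Hence $1-c_{n,k}^2\le4/(w+2)$, and \eqref{b2} gives
\[
\frac{\lambda_{n,k}}{\si_n}\ge1-\frac{12}{w(w+2)}\ge1-\frac{48}{n^2-4}.
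\]
For $k\le2$ the same bound follows from \eqref{b1}. This proves (i). Part (ii) is proved in Appendix~\ref{app}.

For $C'\sqrt n\le k\le n/2$, part (iii) follows from (i) and (ii) if $C'$ is large. For $3\le i\le(\frac12+\varepsilon)n$ we have $1-c_{n,i}^2=O(\varepsilon+\frac1n)$. So for $\frac n2<k\le(\frac12+\varepsilon)n$, Proposition~\ref{model} gives $\Ls_{n,k}/\si_n\ge1-O(\frac\varepsilon n+\frac1{n^2})$, while the factor in (ii) is at most $1-\frac1{32n}+\frac C{n^2}$. We choose $\varepsilon$ small and then $C'$ large, which forces $n$ to be large.
\end{proof}

\section{Topological applications}\label{sec.top}

\begin{corollary}\label{handlebody}
Let $n\ge6$, and let $N$ be the boundary of a compact $(n+1)$-manifold with handles of index at most $m$. If $m\le\frac n2$, then
\[
\si(N)\ge\min(\La_{n,1},\La_{n,2})\ge\Bigl(1-\frac2{(n-2)(n-3)}\Bigr)\si_n .
\]
If $m\le\frac n2+1$, then $\si(N)\ge\bigl(1-\frac{48}{n^2-4}\bigr)\si_n$.
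\end{corollary}

\begin{proof}
The manifold $N$ arises from a disjoint union of spheres by surgeries of dimensions at most $m-1$. Apply Theorems~\ref{main} and~\ref{explicit}.
\end{proof}

The first estimate applies to the sphere bundle of any vector bundle over a closed manifold, provided that the dimension of the base does not exceed that of the fiber sphere. In particular it applies to all products of two spheres.

\begin{corollary}
For $n\ge6$ and $1\le m\le n-1$,
\[
\frac{(n-1)(n-4)}{(n-2)(n-3)}\,\si_n\le\si(S^m\times S^{n-m})\le\si_n .
\]
For all large $m$ we have $\si(S^m\times S^m)>\mu(\mR^m\times\mS^m)+\frac12$.
\end{corollary}

The last statement follows from Theorem~\ref{explicit}(ii). Thus the limit of product metrics studied in \cite{AFP} does not give the Yamabe invariant of $S^m\times S^m$ when $m$ is large.

The second estimate in Corollary~\ref{handlebody} applies to homotopy spheres $\Sigma$ of dimension $n=2m-1\ge7$ which bound parallelizable manifolds. They bound $(m-1)$-connected manifolds \cite{KM}, and these have handles of index at most $m$. Hence $\si(\Sigma)\ge\si_n-O(1/n)$.

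\appendix
\section{An upper bound for $\La_{n,k}$}\label{app}

We prove Theorem~\ref{explicit}(ii). Let $\bar\mu$ be the infimum of the Yamabe quotient of $\mM_0$ over functions of the Euclidean variable alone. Clearly $\mu_0\le\bar\mu$. The exponent $p_n$ is subcritical on $\mR^v$, so $\bar\mu$ is attained by a Gagliardo--Nirenberg extremal \cite{We}. After normalization in $L^{p_n}$, this is a positive solution of the Yamabe equation on $\mM_0$ with constant $\bar\mu$, and it lies in $L^2\cap L^\infty$. Such solutions are among those over which the infimum defining $\La_{n,k}$ is taken, see \cite[Section~2.1]{ADH4}. Hence $\La_{n,k}\le\bar\mu$ as well.

We test with the dilates of $u=(1+|x|^2)^{-(n-2)/2}$. Put $m:=n-v/2$ and
\[
I(s):=\int_{\mR^v}(1+|x|^2)^{-s}\,dx=\pi^{v/2}\,\frac{\Gamma(s-v/2)}{\Gamma(s)}.
\]
Then $\int u^2=I(n-2)$, $\int u^{p_n}=I(n)$ and $a_n\int|du|^2=2v(m-2)I(n-2)$. The best dilation gives
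\[
\bar\mu\le n\,\omega_w^{2/n}\,(2(m-2))^{v/n}(w-1)^{w/n}\,\frac{I(n-2)}{I(n)^{2/p_n}},
\]
that is,
\[
\Bigl(\frac{\bar\mu}{\si_n}\Bigr)^{n/2}\le\frac{\omega_w(w-1)^{w/2}}{\omega_n(n-1)^{n/2}}\cdot(2(m-2))^{v/2}\cdot I(n)\cdot\Bigl(\frac{(n-1)(n-2)}{(m-1)(m-2)}\Bigr)^{n/2}.
\]
Let $k\le2n/3$. By Stirling's formula, up to factors $1+O(1/n)$ which are uniform in $k$, the four terms on the right equal
\[
(2\pi e)^{-v/2},\qquad(2m)^{v/2}e^{-v/m},\qquad(\pi e)^{v/2}\sqrt{\frac nm}\,\frac{m^m}{n^n},\qquad\Bigl(\frac nm\Bigr)^ne^{3v/(4m)}.
\]
Their product is $\sqrt{n/m}\,e^{-v/(4m)}$. With $y:=v/(2n)$ its logarithm is
\[
-\frac12\ln(1-y)-\frac y{2(1-y)}=\frac12\sum_{i\ge1}\Bigl(\frac1i-1\Bigr)y^i\le-\frac{y^2}4 .
\]
Therefore $\bar\mu/\si_n\le1-\frac{v^2}{8n^3}+O(n^{-2})$, which proves the claim.

\end{document}
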